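\documentclass{article}
\usepackage[title]{appendix}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathsf e}
\newcommand{\hd}[1]{\overline{#1}}
\newcommand{\tl}[1]{\underline{#1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}

\title{Condition (T) and invariant measures for random walks\\
in Dirichlet and hypergeometric environments}
\author{Claude}
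\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random walks on $\Z^d$, $d\ge2$, in the hypergeometric environments of Orenshtein and Sabot, a class of one-dependent models that contains the i.i.d.\ Dirichlet environments. We prove that Sznitman's condition (T) holds whenever the weights are not symmetric. For Dirichlet environments this settles a conjecture of Bouchet, Ram\'irez, Sabot and dos Santos. Leaving aside only symmetric weights in dimension two, we also show that the Green function has a moment of order $s$ if and only if $s<\kappa$, and that the process seen from the walker has an absolutely continuous invariant probability measure if and only if $\kappa>1$, where $\kappa$ is the usual trapping parameter. In particular, a planar walk with non-symmetric weights is ballistic exactly when $\kappa>1$.
\end{abstract}

\section{Introduction}

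Most limit theorems for non-balanced random walks in i.i.d.\ environment in dimension $d\ge2$ rest on a quantitative form of directional transience. The standard one is Sznitman's condition (T) \cite{Szn01}, which asks for exponential decay of backtracking probabilities. Under uniform ellipticity it is equivalent to a stretched exponential version (T$'$) and to a polynomial version \cite{BDR14,GR20}, and the last two remain equivalent under weaker ellipticity \cite{CR14}. These conditions are hard to check from the law of the environment. The recent preprint \cite{Ope26} proves that directional transience implies ballisticity in uniformly elliptic i.i.d.\ environments. That theorem does not assert (T). Nor does it apply to the environments considered here, in which a directionally transient walk can have zero speed.

Dirichlet environments are statistically invariant under time reversal, and much is known about them as a result (see \cite{ST17}). Non-symmetric weights give directional transience \cite{ST11,Bou13,Tou15}. For $d\ge3$, the moments of the Green function and the existence of an invariant measure seen from the walker are governed by an explicit parameter $\kappa$ \cite{Sab11,Sab13}. Condition (T), however, was known only when $\sum_{i\le d}|\al_i-\al_{i+d}|>1$ \cite{ES06,Tou09}, and (T$'$) also when one weight is very small \cite{BRS16}. It is conjectured in \cite{BRS16} for (T$'$), and in \cite{BSS16} for (T), that any asymmetry of the weights suffices. In dimension two, Perrel and Sabot \cite{PS} constructed the invariant measure for $\kappa>1$ assuming (T$'$).

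Orenshtein and Sabot \cite{OS18} extended time reversal to one-dependent walks in hypergeometric environment. For $d\ge3$ they proved that the Green function has moments of order $s<\min_i\al_i$, and that an absolutely continuous invariant measure exists if and only if $\kappa>1$.

In this paper we prove (T) for all non-symmetric weights and all $d\ge2$, in the whole hypergeometric class. We also extend both theorems of \cite{OS18} to non-symmetric weights in the plane, and obtain the optimal exponents in every dimension. The planar results and condition (T) are new already for Dirichlet environments. We do not settle the case of symmetric weights in the plane, where the walk is expected to be recurrent.

The proof has three steps. Time reversal implies that a walk started from a spread-out distribution is unlikely to visit any given site. Its quenched probabilities are then concentrated, by an inequality derived from the theory of query algorithms \cite{ODS07,SS10}. Hence, in a box of size $\ell$, every point is within polylogarithmic distance of a site from which the walk has a good chance to run far ahead. Next, an energy estimate shows that the walk cannot avoid these sites, which gives superpolynomial decay of backtracking. Finally, we obtain exponential decay by observing the walk and its time reversal together on a family of random Lipschitz surfaces.

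\section{Statement of the results}

\subsection{The model on $\Z^d$}

Throughout, $d\ge2$. Let $\ee_1,\dots,\ee_d$ be the canonical basis and $\ee_{d+i}=-\ee_i$. A directed edge $e$ of $\Z^d$ has a tail $\tl e$, a head $\hd e$ and a reversal $\check e$. An \emph{arc at $x$} is a pair of edges $(e,e')$ with $\hd e=x=\tl e'$.

Fix positive numbers $(\al_i)_{i\le 2d}$ and $(Z_{i,j})_{i,j\le 2d}$. If $e$ and $e'$ have directions $\ee_i$ and $\ee_j$, put $\al_e=\al_i$ and $Z_{e,e'}=Z_{i,j}$. Under $\PP$ the probability vectors $u^x=(u_e)_{\tl e=x}$, $x\in\Z^d$, are independent, with density on the simplex proportional to
\begin{equation}\label{eq:density}
\prod_{\tl e'=x}u_{e'}^{\al_{e'}-1}\ \prod_{\hd e=x}\Big(\sum_{\tl e'=x}Z_{e,e'}u_{e'}\Big)^{-\al_e}.
\end{equation}
The \emph{hypergeometric environment} is the transition kernel on edges given, for each arc $(e,e')$, by
\begin{equation}\label{eq:omega}
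\om(e,e')=\frac{Z_{e,e'}u_{e'}}{\sum_{\tl f=\hd e}Z_{e,f}u_f}.
\end{equation}
We write $P_{e,\om}$ for the quenched law of the Markov chain $(X_n)$ started at $e$, and $\PP_e$ for the annealed law. The position of the walker is $Y_n=\hd X_n$, and $e_0$ always denotes an edge with head $0$. When $Z\equiv1$, $(Y_n)$ is the random walk in i.i.d.\ Dirichlet environment with weights $(\al_i)$. Set
\[
b=\sum_{i=1}^{2d}\al_i\ee_i,\qquad
\kappa=2\sum_{i=1}^{2d}\al_i-\max_{1\le i\le d}(\al_i+\al_{i+d}).
\]
The weights are \emph{symmetric} if $b=0$. The number $\kappa$ is the least total weight of the edges leaving a pair of neighbours. It is the parameter of \cite{Tou09,Sab11,Sab13}, with which \cite{OS18} identifies its own $\kappa$; the formula printed in the arXiv version of \cite{OS18} has misprints.

\subsection{Condition (T)}

\begin{thm}\label{thm:T}
Let $d\ge2$ and let $l\in\R^d$ satisfy $l\cdot b>0$. Then $Y_n\cdot l\to+\infty$ $\PP_{e_0}$-a.s., and there are $c,C>0$ such that for all $L>0$,
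\[
\PP_{e_0}\Big[\inf_{n\ge0}Y_n\cdot l\le -L\Big]\le Ce^{-cL}.
\]
\end{thm}

Condition (T) in direction $l$ requires that, for all $l'$ near $l$ and all $a>0$, the annealed probability of leaving the slab $\{-aL<x\cdot l'<L\}$ on its negative side decays exponentially in $L$. It therefore holds in every direction of the open half-space $\{l\cdot b>0\}$.

\begin{rem}
In the Dirichlet case (T) fails by symmetry when $b=0$, so it is equivalent to $b\neq0$. Theorem \ref{thm:T} also removes the hypothesis of type (T) from known results. For instance, if $b\ne0$ and $\kappa>2$, the Dirichlet walk satisfies the annealed functional central limit theorem by \cite[Theorem 3]{BRS16}, and the quenched one by \cite[Theorem 1.1 and Section 2]{BSS16}.
\end{rem}

\subsection{Order of the Green function}

Let $G(e,e')$ be the $P_{e,\om}$-expected number of visits to the edge $e'$. Then $\mathsf G=\sum_{\hd e=0}G(e_0,e)$ is the expected number of visits to the origin.

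\begin{thm}\label{thm:green}
Assume $d\ge3$ or $b\neq0$. For $s>0$, $\E[\mathsf G^s]<\infty$ if and only if $s<\kappa$.
\end{thm}

For $d\ge3$ this is \cite[Theorem 1]{Sab11} in the Dirichlet case, and the full range was anticipated in \cite[Remark 2.2]{OS18}.

\subsection{Invariant measure for the walker point of view}

Let $\Omega$ be the space of environments and $(\tau_x\om)(e,e')=\om(e+x,e'+x)$. Since the walk remembers its last step, the process seen from the walker is $(X_n-Y_n,\tau_{Y_n}\om)$. It is a Markov chain on $\{e:\hd e=0\}\times\Omega$. Absolute continuity refers to the product of the counting measure and $\PP$.

\begin{thm}\label{thm:inv}
Assume $d\ge3$ or $b\ne0$.
\begin{enumerate}
\item If $\kappa>1$, the process seen from the walker has a unique absolutely continuous invariant probability measure. For $p\ge1$, its density is in $L^p$ if and only if $p<\kappa$. Moreover $Y_n/n\to\lambda b$ $\PP_{e_0}$-a.s.\ for some deterministic $\lambda>0$.
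\item If $\kappa\le1$, there is no such measure, and $Y_n/n\to0$ $\PP_{e_0}$-a.s.
\end{enumerate}
\end{thm}

For $d\ge3$, the existence criterion and the $L^p$ bound are \cite[Theorem 2.4]{OS18}. Our proof covers all cases at once.

\section{Main tools}\label{sec:tools}

We write $|\cdot|$ for the supremum norm, $B(x,m)=\{y\in\Z^d:|y-x|\le m\}$ and $B_m=B(0,m)$. Constants $c,C>0$ may depend on $d,\al,Z$ and on other fixed parameters, but never on a domain or a scale. A quantity is $O(\ell^{-\infty})$ if it is $O(\ell^{-M})$ for every $M$. An event is \emph{overwhelmingly likely} if its complement has probability $O(\ell^{-\infty})$. A path \emph{along} a segment or a ray is a lattice path that is monotone in each coordinate and stays within distance $d$ of it.

By \eqref{eq:density}, the density of $u^x$ with respect to the Dirichlet law is bounded above and below. By \eqref{eq:omega},
\begin{equation}\label{eq:compare}
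cu_{e'}\le\om(e,e')\le Cu_{e'}.
\end{equation}
In particular $|\log\om(e,e')|$ has a finite exponential moment. Also, replacing the initial edge by another edge with the same head changes the quenched probability of an event concerning $(Y_n)$ by a bounded factor.

\subsection{Time reversal and stationary flows}

Formulas \eqref{eq:density} and \eqref{eq:omega} make sense on any finite directed graph with positive parameters $(\al_e)$ and $(Z_{e,e'})$. We use the following result \cite[Corollary 4.3]{OS18}, which extends the Dirichlet case of \cite{Sab11}.

\begin{quote}
Suppose that the graph is strongly connected and that $\sum_{\tl e=x}\al_e=\sum_{\hd e=x}\al_e$ at each vertex. Let $\pi$ be the invariant measure of $\om$. Then $\check\om(\check e',\check e)=\pi(e)\om(e,e')/\pi(e')$ is a hypergeometric environment on the reversed graph, with parameters $\check\al_{\check e}=\al_e$ and $\check Z_{\check e',\check e}=Z_{e,e'}$.
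\end{quote}
Parallel edges are allowed, since they can be subdivided. On $\Z^d$ the parameters $(\check\al,\check Z)$ define another model of our class, the \emph{reversed model}, in which $b$ is replaced by $-b$.

Let $D\subset\Z^d$ be finite. Denote by $\partial^-D$ and $\partial^+D$ the sets of edges entering and leaving $D$, and by $E_D$ the set of edges with an endpoint in $D$. Let $T_D=\inf\{n\ge0:Y_n\notin D\}$, and let $G_D(e,f)$ be the $P_{e,\om}$-expected number of visits to $f$ at times $n\le T_D$. Take independent $\mathrm{Gamma}(\al_e,1)$ variables $\gamma_e$, independent of $\om$. The \emph{stationary flow} in $D$ is
\[
z(f)=z_D(f)=\sum_{e\in\partial^-D}\gamma_e\,G_D(e,f),\qquad f\in E_D .
\]
It is positive, it equals $\gamma$ on $\partial^-D$, and
\begin{equation}\label{eq:stationary}
z(e')=\sum_{\hd e=\tl e'}z(e)\om(e,e')\qquad\text{if }\tl e'\in D.
\end{equation}
For an arc $(e,e')$ at a vertex of $D$ we set
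\begin{equation}\label{eq:check}
\check\om(\check e',\check e)=z(e)\om(e,e')/z(e').
\end{equation}

\begin{lem}\label{lem:burke}
The variables $z(e)$, $e\in\partial^+D$, are independent with laws $\mathrm{Gamma}(\al_e,1)$. The kernel $\check\om$ has the law of the environment of the reversed model, restricted to $D$.
\end{lem}

\begin{proof}
Contract the complement of $D$ to one vertex $\partial$, and put $Z\equiv1$ there. The weights are balanced at every vertex. Let $S=\sum_{e\in\partial^-D}\gamma_e$. The Dirichlet vector at $\partial$ can be taken to be $(\gamma_e/S)_{e\in\partial^-D}$, and the resulting environment is independent of $S$. The measure $z$ is invariant for it and gives mass $S$ to $\partial^+D$. The reversed transition probabilities are therefore \eqref{eq:check} in $D$, and $(z(e)/S)_{e\in\partial^+D}$ at $\partial$. By the quoted result, the former have the stated law and the latter form a Dirichlet vector with parameters $(\al_e)$. This vector is independent of $S$, which is a Gamma variable of parameter $\sum_{\partial^-D}\al_e=\sum_{\partial^+D}\al_e$.
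\end{proof}

Put $V(e)=\log z(e)-\E\log\gamma_e$. Let $\Theta$ be a non-negative function on the arcs at vertices of $D$. We write $\theta(x)$ for its total mass on the arcs at $x$, and
\[
W(\Theta)=\sum_{(e,e')}\Theta(e,e')\big(V(e)-V(e')\big).
\]
If $\Theta$ is the indicator of the arcs of a path, this sum telescopes. The next lemma is a logarithmic form of the flow method of \cite{Sab13,OS18}.

\begin{lem}\label{lem:fluct}
Let $\xi(e,e')$ and $\check\xi(e,e')$ be the variables $\log\om(e,e')$ and $\log\check\om(\check e',\check e)$ minus their means. Then
\begin{equation}\label{eq:increment}
V(e)-V(e')=\check\xi(e,e')-\xi(e,e')
\end{equation}
for every arc at a vertex of $D$, and $\E V=0$ on $E_D$. Moreover,
\begin{equation}\label{eq:mgf}
\E\, e^{\lambda W(\Theta)}\le\exp\Big(C\lambda^2\sum_x\theta(x)^2\Big)\qquad\text{whenever }|\lambda|\max_x\theta(x)\le c .
\end{equation}
\end{lem}

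\begin{proof}
By \eqref{eq:check}, $\log z(e)-\log z(e')=\log\check\om(\check e',\check e)-\log\om(e,e')$. By Lemma \ref{lem:burke} the mean of the right side does not depend on $D$. The choice $D=\{\hd e\}$ shows that it equals $\E\log\gamma_e-\E\log\gamma_{e'}$. This proves \eqref{eq:increment}. Since $V$ is centred on $\partial^-D$, it is centred everywhere. Each of the families $\xi$ and $\check\xi$ is centred, independent over vertices, and has an exponential moment. Separating the two by the Cauchy--Schwarz inequality gives \eqref{eq:mgf}.
\end{proof}

In particular, if $D$ is a cube and $e,e'$ are edges inside $D$ at distance at most $m\ge1$, then a single path gives
\begin{equation}\label{eq:twopoint}
\PP\big[|V(e)-V(e')|>t\big]\le2\exp\big(-c\min(t,t^2/m)\big).
\end{equation}

\subsection{Hitting probabilities and concentration}

For $x\in D$ let
\[
I_D(x)=\sum_{e\in\partial^-D}\gamma_e\,P_{e,\om}[Y_n=x\text{ for some }n<T_D].
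\]

\begin{lem}\label{lem:hit}
The variable $I_D(x)$ is stochastically dominated by $\mathrm{Gamma}(\sum_i\al_i,1)$. In particular $\E\, e^{I_D(x)/2}\le C$.
\end{lem}

\begin{proof}
Split $I_D(x)$ according to the edge $f$ by which $x$ is first reached. If $\tl f\notin D$, the contribution of $f$ is $\gamma_f$. If $\tl f\in D$, it is at most $z_{D\setminus\{x\}}(f)$. By Lemma \ref{lem:burke} applied to $D\setminus\{x\}$, these $2d$ bounds are independent $\mathrm{Gamma}(\al_f,1)$ variables.
\end{proof}

The following inequality uses only the independence of the vectors $u^x$. What matters is that the size of $D$ enters the first term through a logarithm. It is proved in Appendix \ref{app:conc}.

\begin{lem}\label{lem:conc}
Let $D$ have $n$ vertices, let $\mu$ be a probability measure on edges with heads in $D$, and let $\cA$ be an event determined by $(X_k)_{k\le T_D}$. Put
\[
F=P_{\mu,\om}[\cA],\qquad h_x=P_{\mu,\om}[Y_k=x\text{ for some }k<T_D].
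\]
Suppose that $a>0$ and $\E\, e^{ah_x}\le A$ for all $x\in D$. Then for $\delta>0$ and $0<t\le1$,
\[
\PP\big[|F-\E F|\ge t\big]\le2\exp\Big(-\frac{t^2}{2\delta(2+\log n)}\Big)+nAe^{-a\delta}.
\]
\end{lem}

\subsection{Local regularity of the flow}

Given a large integer $\ell$, put $r=\lceil(\log\ell)^6\rceil$ and $Q_x=B(x,r)$. Let $\log\bar z_x$ be the average of $V(f)$ over the edges with tail in $Q_x$. For a function $h$ on edges and $U\subset D$, let $\osc_Uh$ be the oscillation of $h$ over the edges with head in $U$, and let
\[
\cE_U(h)=\sum_{\hd e=\tl e'\in U}z(e)\om(e,e')\big(h(e')-h(e)\big)^2 .
\]

\begin{lem}\label{lem:reg}
Fix $\eps,M>0$. There is an integer $K$ such that the following holds for all large $\ell$ and all finite $D$. The vertices of $D$ can be classified as \emph{regular} or \emph{irregular} so that, for each $x$ with $B(x,2r)\subset D$, with probability at least $1-\ell^{-M}$:
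\begin{enumerate}
\item[(a)] there is a connected set $S_x\subset Q_x$ of regular vertices with $|Q_x\setminus S_x|\le K$;
\item[(b)] $z(e)\le\ell^\eps\bar z_x$ whenever $\hd e$ is a regular vertex of $Q_x$;
\item[(c)] $\bar z_x(\osc_{S_x}h)^2\le\ell^{2\eps}\cE_{Q_x}(h)$ for every function $h$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $e$ with $\hd e\in Q_x$. Choose $f$ uniformly among the edges with tail in $Q_x$, and join $e$ to $f$ by a path along the segment $[\hd e,\tl f]$. Let $\Theta$ be the expected indicator of the arcs of this path. Then
\[
W(\Theta)=V(e)-\log\bar z_x,\qquad\theta(y)\le C(1+|y-\hd e|)^{1-d}.
\]
Write $\Theta=\Theta'+\Theta''$, where $\Theta'$ is the restriction to the arcs at vertices of $B(\hd e,K_0)$. We have $\max\theta''\le C/K_0$ and $\sum\theta''(y)^2\le C\log r$. By \eqref{eq:mgf} with $|\lambda|=cK_0$,
\[
\PP\big[|W(\Theta'')|>\tfrac\eps4\log\ell\big]\le2r^{CK_0^2}\,\ell^{-c\eps K_0}.
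\]
Fix $K_0$ so that this is at most $\ell^{-M-1}$ for large $\ell$. We may then take a union bound over $e$.

Let $\zeta_y$ be the maximum of $|\xi|+|\check\xi|$ over the arcs at $y$, and let $\eps'=\eps/(4|B_{K_0}|)$. Call $y$ irregular if $\zeta_{y'}>\eps'\log\ell$ for some $y'\in D\cap B(y,K_0)$. If $\hd e$ is regular, then \eqref{eq:increment} and $\theta\le1$ give $|W(\Theta')|\le\frac\eps4\log\ell$. Also $\om(e,e')\ge c\ell^{-\eps/4}$ for each arc $(e,e')$. Hence, for large $\ell$,
\begin{equation}\label{eq:flat}
\ell^{-\eps}\bar z_x\le z(e)\om(e,e')\le z(e)\le\ell^\eps\bar z_x
\end{equation}
for all arcs at regular vertices of $Q_x$. This gives (b).

The probability that each of $k$ given vertices carries an arc with $|\xi|>\frac{\eps'}2\log\ell$ is at most $(C\ell^{-c\eps'})^k$, and the same holds for $\check\xi$. Since $|B(x,2r)|$ is polylogarithmic, there is a constant $K_1$ such that $Q_x$ has at most $K_1$ irregular vertices with probability at least $1-\ell^{-M-1}$. Let $S_x$ be the union of the coordinate hyperplane slices of $Q_x$ that contain no irregular vertex. There are such slices in every direction, and slices in different directions intersect. Thus $S_x$ is connected. It misses at most $K=K_1^d$ vertices, which gives (a).

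Finally, any two edges with heads in $S_x$ are linked by a chain of at most $|Q_x|+1$ distinct arcs at vertices of $S_x$, traversed in either direction. By \eqref{eq:flat} and Cauchy--Schwarz, $\bar z_x(\osc_{S_x}h)^2\le(|Q_x|+1)\ell^\eps\cE_{Q_x}(h)$. This gives (c).
\end{proof}

\section{Backtracking is superpolynomially unlikely}\label{sec:poly}

In this section $l$ is a Euclidean unit vector with $l\cdot b>0$, and the \emph{level} of $x$ is $x\cdot l$. We fix $i$ with $\ee_i\cdot l\ge1/d$. Our goal is the following weak form of Theorem \ref{thm:T}.

\begin{prop}\label{prop:poly}
We have $\PP_{e_0}[\inf_nY_n\cdot l\le-L]=O(L^{-\infty})$, and $Y_n\cdot l\to+\infty$ $\PP_{e_0}$-a.s.
\end{prop}

\subsection{Free vertices}

Let $\cA_R$ be the event that the walk reaches a level at least $Y_0\cdot l+R$, and that up to this time it stays in $B(Y_0,C_1R)$ and at levels at least $Y_0\cdot l$. The next lemma adapts the flux argument of \cite{ST11,Tou15}.

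\begin{lem}\label{lem:annealed}
There are $c_1,C_1>0$ such that $\PP_e[\cA_R]\ge c_1$ for all edges $e$ and all $R\ge1$.
\end{lem}

\begin{proof}
Let $D$ be the set of vertices with level in $(0,R+1]$ and within Euclidean distance $N$ of the line $\R l$. Let $A$ be the set of edges of $\partial^-D$ whose tail has level at most $0$. Denote by $v$ the volume of the unit ball of $\R^{d-1}$. Counting the lattice lines that cross the base of the cylinder, we find that $A$ contains $(\ee_j\cdot l)_+vN^{d-1}+O(N^{d-2})$ edges of direction $\ee_j$. Therefore
\[
\sum_{e\in A}(\al_e-\al_{\check e})=(b\cdot l)\,vN^{d-1}+O(N^{d-2}).
\]
The mean flow entering through $A$ is $\sum_A\al_e$. By Lemma \ref{lem:burke}, the mean flow leaving through the base is $\sum_A\al_{\check e}$, and that leaving through the side is at most $CRN^{d-2}$. Take $N$ to be a large multiple of $R$. Then
\[
\sum_{e\in A}\al_e\,\PP_e\big[Y_{T_D}\cdot l>R+1\big]\ge cN^{d-1},
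\]
so one of these probabilities is bounded below. We now use translation invariance and \eqref{eq:compare}. There is $c'>0$ such that, from any edge, the following has annealed probability at least $c'$: the walk rises by $R$ before it falls by more than $1$ or moves farther than $CR$. The quenched probability of this event is at least $c'/2$ with $\PP$-probability at least $c'/2$.

Precede this event by $d$ steps in direction $\ee_i$, which raise the level by at least $1$. For some $c''>0$, these steps have quenched probability at least $c''$ with $\PP$-probability at least $1-c'/4$. Hence $\PP_e[\cA_R]\ge c''c'^2/8$.
\end{proof}

Call a vertex $x$ \emph{free} if $P_{e,\om}[\cA_{\ell^2}]\ge c_0$ for every edge $e$ with head $x$.

\begin{lem}\label{lem:free}
If $c_0>0$ is small enough, it is overwhelmingly likely that $B_{r/4}$ contains at least $\sqrt r$ free vertices.
\end{lem}

\begin{proof}
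Let $D=\{y\in B_{\ell^3}:y\cdot l>0\}$. Let $A$ be the set of edges of $\partial^-D$ with direction $\ee_i$ and head in $B_{r/4}$, so that $|A|\ge cr$. We apply Lemma \ref{lem:conc} with $\mu$ uniform on $A$ and $\cA=\cA_{\ell^2}$. For large $\ell$, this event is determined by the walk up to time $T_D$. We have
\[
h_y\le\frac{\E[I_D(y)\mid\om]}{\al_i|A|},
\]
so Lemma \ref{lem:hit} and Jensen's inequality give $\E\, e^{crh_y}\le C$. By Lemma \ref{lem:annealed}, $\E F\ge c_1$. With $\delta=r^{-1/2}$ we obtain
\[
\PP[F\le c_1/2]\le2e^{-c\sqrt r/\log\ell}+C\ell^{3d}e^{-c\sqrt r}=O(\ell^{-\infty}).
\]
If $F>c_1/2$, then at least $c_1|A|/4$ edges $e\in A$ satisfy $P_{e,\om}[\cA_{\ell^2}]\ge c_1/4$. Their heads are distinct, and are free by \eqref{eq:compare} when $c_0$ is small.
\end{proof}

\subsection{The walk cannot avoid the free vertices}

\begin{lem}\label{lem:avoid}
Let $h(e)$ be the $P_{e,\om}$-probability that no free vertex is visited before time $T_{B_\ell}$. It is overwhelmingly likely that $h(e_0)\le e^{-\sqrt\ell}$.
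\end{lem}

\begin{proof}
Fix $M$, and let $\eps=1/20$ and $D=B_{2\ell}$. By Lemmas \ref{lem:reg} and \ref{lem:free} and by \eqref{eq:twopoint}, the following hold outside an event of probability $O(\ell^{d-M})$. For every $x\in B_\ell$, properties (a)--(c) hold and $S_x$ contains a free vertex. In addition, $z(e)\le e^{\ell^{2/3}}\bar z_0$ for all $e\in\partial^+B_\ell$. The rest of the proof is deterministic, and of Caccioppoli type.

For $U\subset B_\ell$ put
\[
\Phi(U)=\sum_{\hd e=\tl e'\in U}z(e)\om(e,e')\big(h(e')^2-h(e)^2\big).
\]
When $\hd e\in B_\ell$ we have $0\le h(e)\le\sum_{e'}\om(e,e')h(e')$. Expanding the square gives $\Phi(U)\ge\cE_U(h)\ge0$, so $\Phi$ is a positive measure on $B_\ell$. By \eqref{eq:stationary},
\begin{equation}\label{eq:flux}
\Phi(U)=\sum_{e\in\partial^+U}z(e)h(e)^2-\sum_{e\in\partial^-U}z(e)h(e)^2\le\sum_{e\in\partial^+U}z(e)h(e)^2 .
\end{equation}

Let $\hd e=x$ with $Q_x\subset B_\ell$. Since $K<r$, the walk from $e$ meets $S_x$ before leaving $Q_x$. Until then $h(X_n)$ is a submartingale. As $h$ vanishes on the edges entering a free vertex, we get $h(e)\le\osc_{S_x}h$. By (c),
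\begin{equation}\label{eq:poincare}
\bar z_x\,h(e)^2\le\ell^{2\eps}\Phi(Q_x).
\end{equation}

Let $2r\le j\le\ell-2r$. Let $U$ be the union of $B_j$ and of the connected components of irregular vertices that meet $B_{j+1}$. By (a), these components have at most $K$ vertices. Every edge of $\partial^+U$ therefore has a regular head in $B_{j+K+1}\setminus B_j$. By \eqref{eq:flux}, (b) and \eqref{eq:poincare},
\[
\Phi(B_{j-2r})\le\Phi(U)\le2d\,\ell^{3\eps}\sum_{x\in B_{j+K+1}\setminus B_j}\Phi(Q_x)
\le\ell^{4\eps}\big(\Phi(B_{j+2r})-\Phi(B_{j-2r})\big).
\]
Thus $\Phi(B_{j+2r})\ge(1+\ell^{-1/5})\Phi(B_{j-2r})$. Iterating, and then using \eqref{eq:flux} with $U=B_\ell$,
\[
\Phi(Q_0)\le e^{-c\ell^{4/5}/r}\,\Phi(B_\ell)\le C\ell^{d}\,e^{\ell^{2/3}-c\ell^{4/5}/r}\,\bar z_0 .
\]
By \eqref{eq:poincare} at $x=0$, $h(e_0)\le e^{-\sqrt\ell}$ for large $\ell$. Since $M$ is arbitrary, the lemma follows.
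\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
It is overwhelmingly likely that the translate of Lemma \ref{lem:avoid} holds for every edge with head in $B_{\ell^3}$. Fix such an environment and divide the trajectory into rounds. In each round we first wait until the walk is at a free vertex. We then follow it until the event $\cA_{\ell^2}$, for the walk restarted there, has either occurred or failed. In the first case the round is successful.

Let $m=\lceil\log^2\ell\rceil$. Outside an event of quenched probability at most $me^{-\sqrt\ell}+(1-c_0)^m$, one of the first $m$ rounds is successful, and no waiting period up to that round moves the walk farther than $\ell$. Each of these rounds moves the walk by at most $C\ell^2$ and lowers its level by at most $d\ell+1$. Taking $\ell=\lceil\sqrt{2L}\rceil$, we obtain
\begin{equation}\label{eq:stage}
\PP_{e_0}\big[\text{the walk reaches level $L$ while staying in $B_{L^2}$ and above level $-L/2$}\big]=1-O(L^{-\infty}).
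\end{equation}

Now run successive stages $k=0,1,\dots$, where stage $k$ is the event in \eqref{eq:stage} at scale $L_k=2^kL$, relative to the current position. If the earlier stages succeed, stage $k$ starts in $B_{L_k^2}$ at a level at least $L_k-L$. By a union bound over its initial edge, the probability that some stage fails is at most $\sum_kCL_k^{2d}\,O(L_k^{-\infty})=O(L^{-\infty})$. If no stage fails, the level exceeds $L_k/2-L$ throughout stage $k$. Both claims follow.
\end{proof}

\section{The Green function has moments up to order $\kappa$}\label{sec:green}

In this section we prove Theorem \ref{thm:green}.

\subsection*{Lower bound}

Choose $i$ attaining the maximum in the definition of $\kappa$. Call the pair $\{x,x+\ee_i\}$ a \emph{$t$-trap} if $u_e\ge1-1/t$ for both edges $e$ joining its two vertices. Comparison with the Dirichlet law gives, for $t\ge2$,
\begin{equation}\label{eq:trap}
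ct^{-\kappa}\le\PP[\{x,x+\ee_i\}\text{ is a $t$-trap}]\le Ct^{-\kappa}.
\end{equation}
By \eqref{eq:compare}, each step leaves a $t$-trap with probability at most $C/t$. For large $t$, a walk in a $t$-trap therefore stays there for $t$ steps with probability at least $c$. Hence $\PP[\mathsf G\ge ct]\ge ct^{-\kappa}$ and $\E[\mathsf G^\kappa]=\infty$.

\subsection*{Upper bound}

Since $\mathsf G\le\sum_{\hd e=0}G(e,e)$, it suffices to bound $G(e_0,e_0)$. Fix $\eps<1/8$ and $M>\max(d,\kappa)$, and take $K$ from Lemma \ref{lem:reg}. Let $\ell$ be large, let $N$ be large depending on $\ell$, and let $D=B_{3N}$. We claim that, with probability at least $1-C\ell^{-M}$, property (a) holds at $0$ and
\begin{equation}\label{eq:claim}
G_{B_N}(e,e)\le\ell^{5\eps}\qquad\text{for all $e$ with }\hd e\in S_0\cap B_{K+1}.
\end{equation}

For such an edge let $h(f)=P_{f,\om}[X_n=e\text{ for some }n<T_{B_N}]$. This function is harmonic on its support, except at $e$. So \eqref{eq:stationary} gives
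\[
\cE_D(h)=2\sum_fz(f)h(f)\Big(h(f)-\sum_{f'}\om(f,f')h(f')\Big)=\frac{2z(e)}{G_{B_N}(e,e)}.
\]
By (b), $z(e)\le\ell^\eps\bar z_0$. To prove \eqref{eq:claim} it is thus enough to show that
\begin{equation}\label{eq:energy}
\cE_D(h)\ge c\,\ell^{-3\eps}\bar z_0 .
\end{equation}

\emph{The case $b\neq0$.} Apply Section \ref{sec:poly} with $l$ one of the vectors $\ee_j$ such that $\ee_j\cdot b>0$. By Lemma \ref{lem:free}, translated by $\lceil r/2\rceil l$, it is overwhelmingly likely that $Q_0$ contains at least $\sqrt r$ free vertices of level at least $r/4$. One of them, say $y$, lies in $S_0$. By Proposition \ref{prop:poly} and Markov's inequality, it is also overwhelmingly likely that from every edge with head in $B_{\ell^3}$ the walk has quenched probability at least $1/2$ of never falling by $\ell^2$. Then a walk started at $y$ stays forever at levels at least $r/4$ with probability at least $c_0/2$. Consequently $h\le1-c_0/2$ on the edges entering $y$, while $h(e)=1$. So $\osc_{S_0}h\ge c_0/2$, and (c) gives \eqref{eq:energy}.

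\emph{The case $d\ge3$.} For each $x\in B_{2N}$ we use Lemma \ref{lem:reg} at the scale $\ell_x=\ell(1+|x|)$. In this paragraph $r_x$, $Q_x$, $S_x$ and $\bar z_x$ refer to that scale. Properties (a)--(c) hold for all these $x$ with probability at least $1-C\ell^{-M}$.

We first control $\bar z_x$. Start from a uniform edge with tail in $Q_x$, and continue along a ray of uniform direction until the path leaves $D$. Let $\Theta$ be the expected indicator of its arcs and $\nu$ the law of its last edge. Then
\[
\log\bar z_x=W(\Theta)+\sum_{f\in\partial^+D}\nu(f)V(f),\qquad
\theta(y)\le C(r_x+|y-x|)^{1-d},\qquad\nu(f)\le\theta(\tl f).
\]
As $d\ge3$, both $\max\theta$ and $\sum\theta(y)^2$ are at most $C/r_x$. By Lemma \ref{lem:burke}, the variables $V(f)$, $f\in\partial^+D$, are independent and centred, with an exponential moment. Together with \eqref{eq:mgf}, this gives $\PP[|\log\bar z_x|>1]\le Ce^{-cr_x}$. We may therefore assume that $|\log\bar z_x|\le1$ for all $x\in B_{2N}$.

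Let $m(x)$ be the maximum of $h$ over the edges with head in $S_x$. Then $m(0)=1$, and $m(x)=0$ if $|x|=2N$. For neighbours $x,x'$ the sets $S_x$ and $S_{x'}$ intersect, so $|m(x)-m(x')|\le\osc_{S_x}h+\osc_{S_{x'}}h$. Sum this along a ray from $0$ and average over its direction:
\[
1\le C\sum_{x\in B_{2N}}(1+|x|)^{1-d}\osc_{S_x}h .
\]
Since $\sum_x(1+|x|)^{5/2-2d}<\infty$, Cauchy--Schwarz and (c) yield
\[
1\le C\ell^{2\eps}\sum_{x\in B_{2N}}(1+|x|)^{-1/4}\cE_{Q_x}(h)\le C\ell^{2\eps}(\log\ell)^{6d}\,\cE_D(h).
\]
The last step uses that, for each $y$, the sum of $(1+|x|)^{-1/4}$ over the $x$ with $y\in Q_x$ is at most $C(\log\ell)^{6d}$. This proves \eqref{eq:energy}, and with it the claim.

\medskip
Assume \eqref{eq:claim}. If $0\in S_0$, it bounds $G_{B_N}(e_0,e_0)$ directly. Otherwise let $U\subset B_K$ be the component of $0$ in $Q_0\setminus S_0$. Each sojourn of the walk in $U$ contains on average at most $G_{B_K}(e_0,e_0)$ visits to $e_0$. Each sojourn after the first is immediately preceded by a visit to one of the edges in \eqref{eq:claim}. In both cases, $G_{B_N}(e_0,e_0)\le C\ell^{5\eps}G_{B_K}(e_0,e_0)$. Letting $N\to\infty$,
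\begin{equation}\label{eq:tail}
\PP[G(e_0,e_0)>\ell]\le C\ell^{-M}+\PP\big[G_{B_K}(e_0,e_0)>c\,\ell^{1-5\eps}\big].
\end{equation}

By the matrix-tree theorem, $G_{B_K}(e_0,e_0)$ is a ratio of two fixed polynomials with non-negative coefficients in the variables $\om(e,e')$. By \eqref{eq:compare}, replacing each $\om(e,e')$ by $u_{e'}$ changes it by a bounded factor. It is therefore at most a constant times the Green function at $0$ of the ordinary walk with transition probabilities $(u_e)$, killed outside $B_K$. In a Dirichlet environment, this killed Green function has finite moments of all orders $s<\kappa$ \cite[Theorem 3]{Tou09}. The same holds under $\PP$, whose restriction to $B_K$ has a bounded density with respect to the Dirichlet law. Thus the right side of \eqref{eq:tail} is $O(\ell^{-s(1-5\eps)})$ for every $s<\kappa$. Since $\eps$ is arbitrarily small, Theorem \ref{thm:green} follows. \qed

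\section{Proof of condition (T)}\label{sec:T}

Let $l\cdot b>0$. In view of Proposition \ref{prop:poly}, Theorem \ref{thm:T} follows by summing the following bound over the edges $e$ with $\tl e\cdot l\le-L$:
\begin{equation}\label{eq:target}
\PP_{e_0}[X_n=e\text{ for some }n]\le Ce^{-c|x|},\qquad x=\tl e,\quad x\cdot l<0 .
\end{equation}
Fix such an edge with $|x|$ large. Let $D$ be a cube containing $e_0$ and $e$; all estimates will be uniform in $D$. Extend $\check\om$ independently outside $D$, so that it is an environment of the reversed model on all of $\Z^d$. We make no assumption on the joint law of $\om$ and $\check\om$.

\subsection*{Good blocks}

Choose linear coordinates $(t,p):\R^d\to\R\times\R^{d-1}$ such that $t(y)$ is a positive multiple of $y\cdot l$ and $p(b)=0$. Scale them so that a lattice step changes each coordinate by at most $1$. Let $m$ be a large integer.

A vertex $y$ is \emph{$\om$-good} if, from every edge with head $y$, the following event has quenched probability at least $15/16$: the walk reaches $\{t\ge t(y)+10m\}$ while staying in $\{t>t(y)-m,\ |p-p(y)|<m\}$. If this event fails, then one of the linear forms $t$ and $t\pm20p_k$ falls by at least $m$. All these forms are positive on $b$. By Proposition \ref{prop:poly} and Markov's inequality, $y$ is $\om$-good with probability $1-O(m^{-\infty})$. We define \emph{$\check\om$-good} in the same way, with $\check\om$ and $-t$ in place of $\om$ and $t$. The same estimate holds, by Proposition \ref{prop:poly} for the reversed model.

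The \emph{block} of $y$ is $a(y)=(\lfloor t(y)/m\rfloor,\lfloor p(y)/m\rfloor)\in\Z\times\Z^{d-1}$. A block $(s,v)$ is \emph{good} if all vertices in the blocks $(s,v)$ and $(s+1,v)$ are both $\om$-good and $\check\om$-good. Otherwise it is \emph{bad}. For each of the two environments separately, this condition has a range of dependence, measured in blocks, that is bounded uniformly in $m$. Among $k$ bad blocks, at least half are bad because of the same environment. Consequently, for any $\eta>0$ we can choose $m$ so that any $k$ given blocks are all bad with probability at most $\eta^k$.

\subsection*{Lipschitz surfaces}

The following construction is a variant of Lipschitz percolation \cite{DDGHS10}. From a block $(s,v)$ we allow a \emph{forward move} to $(s+1,v')$, for any $v'$ with $|v'-v|\le1$, at cost $0$. We also allow a \emph{backward move} to $(s-1,v)$, at cost $1$ if $(s,v)$ is good and at cost $0$ if it is bad. Let $w(s,v)$ be the least cost of a path of moves from the block $0$ to $(s,v)$. Put $N=|a(x)|$.

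There are at most $(3^{d-1}+1)^k$ paths of $k$ moves from $0$. Fix $\eta$ small, and $m$ accordingly; from now on constants may depend on $m$. With probability at least $1-Ce^{-N}$, every self-avoiding path of $k\ge N$ moves from $0$ departs from at most $k/4$ bad blocks. We work on this event. A path ending at a block with $s\le0$ has at least $k/2$ backward moves. Therefore
\[
w(s,v)\ge|(s,v)|/4\qquad\text{if }s\le0\text{ and }|(s,v)|\ge N .
\]
It follows that for each integer $j\ge0$ there is a function $F_j:\Z^{d-1}\to\Z$ with $\{w\le j\}=\{(s,v):s\ge F_j(v)\}$. Because forward moves are free, $F_j$ is $1$-Lipschitz. Because backward moves from bad blocks are free, each block $(F_j(v),v)$ is good. Also $F_{j+1}\le F_j-1$ and $F_0(0)\le0$.

For a vertex $y$ with $a(y)=(s,v)$, put $\sigma_j(y)=s-F_j(v)$. A lattice step changes $\sigma_j$ by at most $2$. We have $\sigma_{j+1}\ge\sigma_j+1$ and $\sigma_j(0)\ge j$, and $\sigma_j(x)<0$ for $j<N/4$. Let $n=\lfloor N/40\rfloor-2$, and for $j\in\{10,20,\dots,10n\}$ define
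\[
\Lambda_j=\{|\sigma_j|\le3\},\qquad\Sigma_j=\{\sigma_j\in\{0,1\}\}.
\]
The layers $\Lambda_j$ are disjoint. The origin is on the positive side $\{\sigma_j>3\}$ of each of them, and $x$ is on the negative side $\{\sigma_j<-3\}$. All vertices of $\Sigma_j$ are good for both environments. The event defining $\om$-goodness, started in $\Sigma_j$, keeps $\sigma_j\ge-2$ and ends with $\sigma_j\ge9$. The one defining $\check\om$-goodness keeps $\sigma_j\le3$ and ends with $\sigma_j\le-8$. Hence, from any edge with head in $\Sigma_j$:
\begin{equation}\label{eq:sides}
\begin{aligned}
&\text{the $\om$-walk leaves $\Lambda_j$ on the negative side with probability at most }1/16,\\
&\text{the $\check\om$-walk leaves $\Lambda_j$ on the positive side with probability at most }1/16 .
\end{aligned}
\end{equation}

\subsection*{Reading a path in both directions}

The last step is in the spirit of the forward--backward estimates of \cite{LZ88}. Let $\Gamma$ be the set of finite trajectories from $e_0$ to $e$ that stay in $D$ and visit neither edge at an intermediate time. No element of $\Gamma$ is a prefix of another, and the same is true of their reversals. By \eqref{eq:check},
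\begin{equation}\label{eq:reverse}
z(e_0)P_{e_0,\om}[\pi]=z(e)P_{\check e,\check\om}[\check\pi],\qquad\pi\in\Gamma .
\end{equation}

Consider the sequence of vertices from $0$ to $x$ determined by $\pi\in\Gamma$. A \emph{passage} is a maximal time interval spent in one layer $\Lambda_j$ during which $\Sigma_j$ is visited. This notion is unchanged by reversing time. The path can change sides of $\Lambda_j$ only through a passage. It starts on the positive side and ends on the negative side. So if it makes $q_j$ passages in $\Lambda_j$, then $q_j\ge1$, and
\[
\#\{\text{passages entered from the positive side}\}+\#\{\text{passages left on the negative side}\}=q_j+1 .
\]
Sum over $j$, and let $q\ge n$ be the total number of passages. Either at least $q/2$ passages of $\pi$ are left on the negative side, or at least $q/2$ passages of $\check\pi$ are left on the positive side.

Apply \eqref{eq:sides} and the strong Markov property at the first visit to $\Sigma_j$ in each passage. The probability that at least half of the first $q$ passages of the $\om$-walk are left on the negative side is at most $2^q16^{-q/2}=2^{-q}$. The corresponding bound holds for the $\check\om$-walk. Using \eqref{eq:reverse} for the paths of the second kind, and summing over $q\ge n$, we get
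\[
P_{e_0,\om}[\Gamma]\le2^{1-n}\Big(1+\frac{z(e)}{z(e_0)}\Big).
\]
Decomposing at the last visit to $e_0$, the quenched probability of visiting $e$ before leaving $D$ is at most $G(e_0,e_0)P_{e_0,\om}[\Gamma]$. By Theorem \ref{thm:green} and \eqref{eq:twopoint}, both $G(e_0,e_0)$ and $z(e)/z(e_0)$ are at most $2^{n/3}$ outside an event of probability $Ce^{-cN}$. Since $N$ is comparable to $|x|$, averaging and letting $D\uparrow\Z^d$ gives \eqref{eq:target}. This proves Theorem \ref{thm:T}. \qed

\section{Proof of the invariant measure criterion}\label{sec:inv}

We now prove Theorem \ref{thm:inv}. Extend a density $f$ on $\{e:\hd e=0\}\times\Omega$ to all edges by the rule $f(e+x,\om)=f(e,\tau_x\om)$. Then $f$ is invariant if and only if, almost surely,
\begin{equation}\label{eq:inv}
f(e')=\sum_{\hd e=\tl e'}f(e)\om(e,e')\qquad\text{for all }e'.
\end{equation}

\subsection*{Uniqueness and ergodicity}

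This part is classical. A non-negative solution of \eqref{eq:inv} that is positive on one edge is positive on all edges. By ergodicity of $\PP$, it is a.s.\ zero or a.s.\ positive. If $f$ and $f'$ are invariant probability densities, then $(f-f')_+$ is subinvariant and integrable, hence invariant. It cannot be a.s.\ positive, so it vanishes and $f=f'$. Thus an absolutely continuous invariant probability measure $\Q$ is unique, and therefore ergodic. It is also equivalent to the reference measure, so Birkhoff's theorem applies under $\PP_{e_0}$.

\subsection*{Existence and velocity for $\kappa>1$}

For $\hd e\in D$ we have $z_D(e)\le I_D(\hd e)\,G(e,e)$, and for $e\in\partial^+D$ the variable $z_D(e)$ is Gamma. By Lemma \ref{lem:hit}, Theorem \ref{thm:green} and H\"older's inequality, the functions
\[
f_D(e)=\E[z_D(e)\mid\om]
\]
are bounded in $L^p(\PP)$, uniformly in $D$ and $e\in E_D$, for each $p\in[1,\kappa)$. Since $\E V=0$, Jensen's inequality gives $\E f_D(e)\ge c$.

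Let $f_n(e)$ be the average of $f_D(e)$ over the $|B_n|$ translates $D$ of $B_n$ that contain $\hd e$. Then $f_n(e+x,\om)=f_n(e,\tau_x\om)$. Only $O(n^{d-1})$ translates contain exactly one endpoint of a given edge. So, by \eqref{eq:stationary}, $f_n$ satisfies \eqref{eq:inv} up to an error $O(1/n)$ in $L^p$. Take a weak subsequential limit $f$ in $L^p$ for some $p\in(1,\kappa)$. It is a non-zero, non-negative solution of \eqref{eq:inv}, and it belongs to $L^p$ for all $p<\kappa$. After normalization it is the required density.

The function $\E f_D-\al$ vanishes on $\partial^\pm D$ and has zero divergence in $D$. Summation by parts gives $\sum_{\hd e\in D}(\E f_D(e)-\al_e)(\hd e-\tl e)=0$. Hence $\sum_{\hd e=0}\E f_n(e)\,(\hd e-\tl e)=b$ for every $n$, and the same holds for $f$. By the ergodic theorem, $Y_n/n\to b/\sum_{\hd e=0}\E f(e)$ almost surely.

\subsection*{Sharpness}

We use the traps of Section \ref{sec:green}, much as in \cite{Tou09,Sab13}. Partition $\Z^d$ into the pairs $\{x,x+\ee_i\}$ with $x\cdot\ee_i$ even. Let $R_n$ be the number of pairs visited up to time $n$. When the walk enters a pair for the first time, the environment in that pair is independent of the past trajectory. By \eqref{eq:trap}, for large $t$ the following event then has conditional probability at least $ct^{-\kappa}$: the pair is a $t$-trap, and the walk stays in it for the next $t$ steps.

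If $\kappa\le1$, the durations of these first sojourns dominate an i.i.d.\ sequence with infinite mean. Hence $R_n/n\to0$ almost surely. Since $|Y_n|\le2R_n$, also $Y_n/n\to0$.

Suppose now that $\Q$ exists. By Theorem \ref{thm:green} the walk is transient, so under $\Q$ it has positive probability of never returning to its starting vertex. Apply Birkhoff's theorem to the times $k$ after which $Y_k$ is never revisited. This gives $\liminf R_n/n\ge c>0$ almost surely. In particular $\kappa>1$, which completes the proof of part 2.

Finally, let $\mathcal T_t$ be the event that the origin belongs to a $t$-trap. The expected number of times $k\le n+t$ with $\tau_{Y_k}\om\in\mathcal T_t$ is at least $ct^{1-\kappa}\E_{e_0}[R_n]$. Dividing by $n$ and letting $n\to\infty$, we get $\Q(\mathcal T_t)\ge ct^{1-\kappa}$. On the other hand $\PP(\mathcal T_t)\le Ct^{-\kappa}$. If the density $f$ of $\Q$ were in $L^\kappa$, H\"older's inequality would give
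\[
\Q(\mathcal T_t)\le C\|f\one_{\mathcal T_t}\|_\kappa\,\PP(\mathcal T_t)^{1-1/\kappa}=o(t^{1-\kappa}),
\]
a contradiction. This completes the proof of part 1. \qed

\begin{appendices}

\section{Concentration of quenched probabilities}\label{app:conc}

We prove Lemma \ref{lem:conc}. The walk is viewed as a randomized algorithm that queries $u^x$ when it first visits $x$. Inequality \eqref{eq:levelone} below is the level-one revealment inequality of O'Donnell--Servedio \cite{ODS07} and Schramm--Steif \cite{SS10}, whose short proof we repeat in this setting. We apply it at each step of a martingale that exposes the environment in random order.

Let $x_1,\dots,x_n$ be a uniform ordering of $D$, independent of the environment. Let $\cF_k$ be generated by $x_1,\dots,x_k$ and $u^{x_1},\dots,u^{x_k}$. Put
\[
M_k=\E[F\mid\cF_k],\qquad\delta_k=\max_{x\in D}\E[h_x\mid\cF_k].
\]
Fix $k<n$ and condition on $\cF_k$. Let $U$ be the set of the $n-k$ unexposed vertices, and write $\mathsf E$ for the expectation over $(u^x)_{x\in U}$ and over the walk. For $x\in U$ define
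\[
\phi_x=\phi_x(u^x)=\mathsf E[F\mid u^x]-M_k .
\]
Then $\mathsf E\phi_x=0$ and $M_{k+1}-M_k=\phi_{x_{k+1}}$.

Let $H_x$ be the hitting time of $x$, and $\mathcal V_x=\{H_x<T_D\}$. The quenched probabilities of $\mathcal V_x$ and of $\cA\setminus\mathcal V_x$ do not depend on $u^x$. It follows that $|\phi_x|\le\mathsf Eh_x\le\delta_k$, and that
\[
\sum_{x\in U}\mathsf E\phi_x^2=\mathsf E\Big[\one_\cA\sum_{x\in U}\phi_x\Big]
=\mathsf E\Big[\one_\cA\sum_{x\in U}\one_{\mathcal V_x}\phi_x\Big]
\le\mathsf E\Big[\Big(\sum_{x\in U}\one_{\mathcal V_x}\phi_x\Big)^2\Big]^{1/2}.
\]
For $x\neq y$, the quenched probability of $\{H_x<H_y<T_D\}$ does not depend on $u^y$. So the cross terms in the square vanish. The diagonal terms are $\mathsf Eh_x\,\mathsf E\phi_x^2\le\delta_k\mathsf E\phi_x^2$. We conclude that
\begin{equation}\label{eq:levelone}
\sum_{x\in U}\mathsf E\phi_x^2\le\delta_k .
\end{equation}
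Since $x_{k+1}$ is uniform on $U$, this gives $\E[(M_{k+1}-M_k)^2\mid\cF_k]\le\delta_k/(n-k)$.

Stop the martingale at the first $k$ with $\delta_k>\delta$. The stopped martingale has increments bounded by $\delta$, and predictable quadratic variation at most $\delta(1+\log n)$. By Freedman's inequality \cite{Fre75}, it ends at distance at least $t$ from $M_0=\E F$ with probability at most
\[
2\exp\Big(-\frac{t^2}{2\delta(1+\log n)+2\delta t/3}\Big).
\]
By Doob's inequality for the submartingales $\exp(a\,\E[h_x\mid\cF_k])$, stopping occurs with probability at most $nAe^{-a\delta}$. Since $M_n=F$, the lemma follows. \qed

\end{appendices}

\end{document}
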